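\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title[Renormalized length and five singular fibers]{Renormalized length and semistable fibrations with five singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-isotrivial semistable family of complex curves over $\PP^1$ with five singular fibers has genus at most $9$, and we exhibit such a family of genus $9$. Hence the minimal number of singular fibers is six in every genus $g\geq 10$. The families of double covers, for which no bound was known, are treated by means of the renormalized length of an elliptic axis in a quasi-Fuchsian $3$-orbifold. We also obtain from this length the sharp Arakelov inequality for hyperelliptic families.
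\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with Szpiro's question of how few singular fibers a semistable family of curves over $\PP^1$ can have. Beauville \cite{Be} showed that a non-isotrivial family has at least four, and that six can be achieved in every genus. Tan \cite{Tan} proved Beauville's conjecture that at least five are needed in genus $g\geq 2$. What remains is to decide between five and six. It has been conjectured, to our knowledge first by Tan, that five is possible only in bounded genus. We prove this conjecture and find the best bound. One step uses a result of Park and Teo \cite{PT}: an elliptic fixed point carries a K\"ahler form whose potential is the renormalized length of the singular geodesic in a quasi-Fuchsian $3$-orbifold.

We fix some notation before stating the results. A \emph{semistable fibration} is a surjective holomorphic map $f:X\to B$ from a smooth complex projective surface to a smooth projective curve of genus $b$, whose fibers are connected reduced nodal curves of genus $g\geq2$ containing no $(-1)$-curves. Let $\Sigma\subset B$ be a set of $s$ points which contains all critical values of $f$, and put $B^\circ=B\setminus\Sigma$. We write $F$ for the class of a fiber, $K_f=K_X-f^*K_B$, and
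\[
\chi_f=\deg f_*\OO_X(K_f)=\chi(\OO_X)-(g-1)(b-1).
\]
Let $s(g)$ be the least number of singular fibers of a non-isotrivial semistable fibration of genus $g$ over $\PP^1$. The next statement combines Theorems \ref{t:bound} and \ref{t:examples} with Tan's inequality $s(g)\geq5$.

\begin{theorem}\label{t:main}
A non-isotrivial semistable fibration over $\PP^1$ with at most five singular fibers has genus $g\leq 9$, and $g=9$ occurs. Moreover,
\[
s(g)=5\quad\text{for } g=2,3,4,5,6,9,\qquad s(g)=6\quad\text{for all } g\geq10 .
\]
\end{theorem}

We do not determine $s(7)$ and $s(8)$.

Five singular fibers were known to force $X$ to be ruled \cite{TTZ}; for the relation between $s$ and the Kodaira dimension see also \cite{LTZ} and \cite{HLZ}. The closest earlier results are those of Casta\~neda-Salazar and Zamora \cite{CZ}, who showed that either $g\leq17$ or $(K_X+F)^2=0$, and of the same authors with Mendes Lopes \cite{CMZ}, who obtained $g\leq 11$ for non-hyperelliptic fibrations. These results rest on Miyaoka's inequality. When $(K_X+F)^2=0$, the fibers are double covers of a fixed curve. This case includes hyperelliptic pencils of every genus, and that method gives no bound for it. We settle it by the following inequality, which is proved as Theorem \ref{t:arakelov}.

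\begin{theorem}\label{t:main2}
Let $f:X\to B$ be a semistable fibration with $s\geq1$ and $2b-2+s>0$. Suppose that $X$ has an involution over $B$ whose quotient is birational over $B$ to $C\times B$, where $C$ is a curve of genus $q$. Then
\[
\chi_f\leq\frac{g+1-2q}{4}\,(2b-2+s).
\]
\end{theorem}

For hyperelliptic fibrations the coefficient is $(g+1)/4$, in place of the coefficient $g/2$ in the Arakelov inequality, and it cannot be lowered. The quotients of the fibers are orbifolds with cone points of order two, and $\chi_f$ is controlled by the areas of $B^\circ$ in the elliptic metrics of Takhtajan and Zograf \cite{TZ} attached to these points. We show that the first variation of the potential of \cite{PT} is, up to a bounded error, the rate at which the limit circle turns about the elliptic axis. The Milnor--Wood inequality then bounds each area. The action on the circle at infinity was used by Morita \cite{Mo}, and its use to bound self-intersections of sections is known in topology; see \cite{BKM}. The point here is that an elliptic fixed point of order $m$ divides the bound by $m$, and that the resulting bounds control $\chi_f$.

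When $(K_X+F)^2>0$, we put conical singularities along the singular fibers. Equal cone angles amount to the method of \cite{Tan}, \cite{CZ} and \cite{CMZ}. To reach the sharp bound we let the angle vary from one component to another, as is done for line arrangements in \cite{BHH}. One numerical possibility survives in genus $10$. It would solve Euler's problem of the thirty-six officers, and so it does not occur.

The paper is arranged as follows. In Section \ref{s:length}, we compute the variation of the renormalized length and bound the area of the base. In Section \ref{s:arakelov}, we deduce Theorem \ref{t:main2}. In Section \ref{s:cone}, we derive the inequalities that come from conical singularities along the fibers. In Section \ref{s:five}, we prove that $g\leq9$, and in Section \ref{s:examples} we give the examples. Appendix \ref{a:boundary} contains the estimate for the hyperbolic metric which is needed at the singular fibers.

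\section{The renormalized length of an elliptic axis}\label{s:length}

Throughout this section $f:X\to B$ is a semistable fibration with $s\geq1$ and $2b-2+s>0$, so that $B^\circ$ has a complete hyperbolic metric. Let $\iota$ be an automorphism of $X$ of order $m\geq2$ with $f\circ\iota=f$, and let $R$ be a section which is fixed pointwise by $\iota$.

No power $\iota^j\neq1$ fixes a component of a fiber pointwise. Indeed, its differential at a smooth point of that fiber would be unipotent and of finite order, hence trivial. In particular $\iota$ acts on each smooth fiber as a rotation of order $m$ about the point of $R$. Let $N$ be the restriction of $\OO_X(-K_f)$ to $R\simeq B$. Over $B^\circ$ it is the line tangent to the fiber, and we give it the norm defined by the hyperbolic metric of the fiber.

\subsection{Quasi-Fuchsian groups}\label{ss:qf}
Fix a point of $B^\circ$, and uniformize $B^\circ$ by the disc $|t|<1$ so that this point corresponds to $t=0$. Write the orbifold $X_0/\langle\iota\rangle$ as $\Gamma\backslash\DD$, where $\Gamma$ is a Fuchsian group acting on the unit disc $\DD$ and the origin lies over $R$. Then $\Gamma$ contains the rotation $z\mapsto e^{2\pi i/m}z$.

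The family defines a holomorphic map from the $t$-disc to the Teichm\"uller space of $\Gamma$. Compose it with the Bers embedding and use the Ahlfors--Weill section \cite{Ah}. For small $|t|$, the fiber $X_t$ is then represented by a harmonic Beltrami differential $\mu_t$ for $\Gamma$, which depends holomorphically on $t$ and vanishes at $t=0$. By Nehari's bound for the Bers embedding and Cauchy's estimate on the $t$-disc,
\begin{equation}\label{e:nehari}
\|\dot\mu\|_\infty\leq3,\qquad\text{where}\quad \dot\mu=\pa_t\mu_t|_{t=0}.
\end{equation}

Let $J_t$ be the quasiconformal homeomorphism of the sphere with Beltrami coefficient $\mu_t$ on $\DD$ and $0$ elsewhere, normalized by $J_t(0)=0$ and $J_t(z)=z+O(1)$ at infinity. It is holomorphic in $t$, and it commutes with $z\mapsto e^{2\pi i/m}z$. Thus $\Gamma_t=J_t\Gamma J_t^{-1}$ is a quasi-Fuchsian group with an elliptic element whose fixed points are $0$ and $\infty$. The domains $\Omega_t=J_t(\DD)$ form a holomorphic family of universal covers of the fibers $X_t$ \cite{Bers}. Hence the vector $\pa_z$ at $z=0$ is a local holomorphic frame of $N$.

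Let $\Psi_t:\DD\to\Omega_t$ be the conformal map with
\[
\Psi_t(0)=0,\qquad \Psi_t'(0)=e^{-\ell(t)}>0 .
\]
The frame $\pa_z$ has norm $2e^{\ell}$. In \cite[Section 5]{PT}, the renormalized length of the axis of an elliptic element with fixed points $w_1$, $w_2$ is found to be
\[
\tfrac12\bigl(\varphi(w_1)+\varphi(w_2)\bigr)+2\log|w_1-w_2|,
\]
where $e^{\varphi}|dz|^2$ is the hyperbolic metric of the region of discontinuity. For $w_1=0$ and $w_2\to\infty$ this is $\ell+\log4$. By \cite[Theorems 5.1 and 5.2]{PT}, the renormalized length is a positive multiple of a potential for the elliptic Takhtajan--Zograf metric. Therefore the first Chern form of $N^{-1}$,
\begin{equation}\label{e:omega}
\omega=\frac{i}{\pi}\,\pa\bar\pa\ell=\frac1{2\pi}\,d*d\ell ,
\end{equation}
is a positive multiple of the pull-back of the Takhtajan--Zograf form to $B^\circ$. In particular $\omega\geq0$. Here $*$ is the Hodge star on $1$-forms.

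\subsection{Variation of the renormalized length}
For $|\xi|=1$, let $u_\xi(t)$ be the unit vector in $N$ tangent to the hyperbolic geodesic of $\Omega_t$ which runs from $0$ to the limit point $J_t(\xi)$. It makes an angle $\alpha_\xi(t)$ with $\pa_z$, where
\[
e^{i\alpha_\xi(t)}=\Psi_t^{-1}\bigl(J_t(\xi)\bigr).
\]
The next lemma says that $\ell-i\alpha_\xi$, a complex length of the axis, is holomorphic up to a bounded error.

\begin{lemma}\label{l:variation}
There is an absolute constant $c_0$ such that, at $t=0$,
\[
\left|\pa_{\bar t}\,(\ell-i\alpha_\xi)\right|\leq c_0\qquad\text{for all }|\xi|=1 .
\]
\end{lemma}

\begin{proof}
Extend $\mu_t$ to $|z|>1$ by reflection in the unit circle, and let $w_t$ be the quasiconformal map with this coefficient which fixes $0$, $1$ and $\infty$. It preserves $\DD$. Since $\mu_t$ is real analytic on $\DD$, both $J_t(z)$ and $w_t(z)$ are smooth in $(t,z)$ for $z\in\DD$, and $w_t(\xi)$ is smooth in $t$ for each $|\xi|=1$ \cite{AB}.

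The maps $\Psi_t^{-1}\circ J_t$ and $w_t$ of $\DD$ have the same Beltrami coefficient and fix $0$. Hence $\Psi_t^{-1}\circ J_t=e^{i\beta(t)}w_t$ with $\beta$ real. This gives
\begin{equation}\label{e:chain}
\pa_zJ_t(0)=e^{-\ell+i\beta}\,\pa_zw_t(0),\qquad \alpha_\xi=\beta+\arg w_t(\xi).
\end{equation}
The left side of the first equality is holomorphic in $t$, and $w_0(z)=z$. So at $t=0$,
\begin{equation}\label{e:dbar}
\pa_{\bar t}(\ell-i\beta)=\pa_z\pa_{\bar t}w_t(0).
\end{equation}

The coefficient of $w_t$ is holomorphic in $t$ inside the unit circle and antiholomorphic outside. If $\hat\mu$ is the reflection of $\dot\mu$, the variational formula for normalized quasiconformal maps \cite{Ah} gives, at $t=0$,
\begin{gather*}
\pa_tw_t(z)=-\frac1\pi\iint\limits_{|\zeta|<1}\dot\mu(\zeta)\,k(z,\zeta)\,d^2\zeta,\qquad
\pa_{\bar t}w_t(z)=-\frac1\pi\iint\limits_{|\zeta|>1}\hat\mu(\zeta)\,k(z,\zeta)\,d^2\zeta,\\
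k(z,\zeta)=\frac{z(z-1)}{\zeta(\zeta-1)(\zeta-z)} .
\end{gather*}
The function $\pa_zk(0,\zeta)=-\zeta^{-2}(\zeta-1)^{-1}$ is integrable over $|\zeta|>1$, and the $L^1$ norm of $k(z,\cdot)$ is bounded for $|z|=1$. By \eqref{e:nehari}, the right side of \eqref{e:dbar} and the first derivatives of $\arg w_t(\xi)$ at $t=0$ are therefore bounded by absolute constants. The lemma follows from \eqref{e:chain}.
\end{proof}

The germs of the sections $u_\xi$ do not depend on the point chosen as center of the $t$-disc. Indeed, the unit circle of $N$ at $t$ is identified with the boundary at infinity of the group $\pi_1(X_t,R(t))$, and the $u_\xi$ are the sections which are locally constant under this identification. They make the unit circle bundle of $N$ into a flat bundle over $B^\circ$, with holonomy by homeomorphisms. This flat structure is invariant under rotation by $2\pi/m$, because $J_t$ and $\Psi_t$ commute with that rotation.

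For any local holomorphic frame of $N$, let $2e^\ell$ be its norm and let $\alpha_\xi$ be the angle from it to $u_\xi$. A change of frame adds a holomorphic function to $\ell-i\alpha_\xi$, so the form $d\alpha_\xi+*d\ell$ is independent of the frame. Its Euclidean norm is $2|\pa_{\bar t}(\ell-i\alpha_\xi)|$, and the hyperbolic metric at $t=0$ is $2|dt|$. Since any point can serve as center, we obtain

\begin{corollary}\label{c:bounded}
At every point of $B^\circ$, the form $d\alpha_\xi+*d\ell$ has hyperbolic norm at most $c_0$.
\end{corollary}

\subsection{The area of the base}
We use the Milnor--Wood inequality in the following form \cite{Wood}, \cite{Ca}. Let $S$ be a compact connected oriented surface with Euler characteristic $e(S)<0$ and boundary curves $c_1,\dots,c_s$, $s\geq1$. Let $\rho$ be a homomorphism from $\pi_1(S)$ to the group of increasing homeomorphisms of $\RR$ which commute with $x\mapsto x+1$. Then the translation numbers satisfy
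\begin{equation}\label{e:MW}
\Bigl|\sum_{j=1}^s\operatorname{rot}\rho(c_j)\Bigr|\leq-e(S).
\end{equation}

As $B^\circ$ is not compact, $N$ has a smooth unit section $u$ over it. Let $\gamma$ be the angle from a local holomorphic frame to $u$. The form
\[
\eta=*d\ell+d\gamma
\]
is independent of the frame, and $d\eta=2\pi\omega$ by \eqref{e:omega}. Write the unit vectors of $N$ as $e^{2\pi ix/m}u$ with $x\in\RR$. The flat structure lifts to $B^\circ\times\RR$, and there it is invariant under $x\mapsto x+1$. Its holonomy is thus a homomorphism $\rho$ of the kind considered in \eqref{e:MW}. Along a flat section we have
\[
\frac{2\pi}{m}\,dx=d\alpha_\xi-d\gamma=(d\alpha_\xi+*d\ell)-\eta .
\]

Let $B_\vep\subset B^\circ$ be the compact surface bounded by the horocycles $c_1,\dots,c_s$ of small length $\vep$. By Corollary \ref{c:bounded}, the holonomy along $c_j$ moves every point of $\RR$ by
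\[
-\frac m{2\pi}\int_{c_j}\eta+O(\vep),
\]
uniformly in the point. The same expression then gives its translation number. Summing over $j$ and using Stokes' theorem and \eqref{e:MW}, we find that
\[
m\int_{B_\vep}\omega\leq2b-2+s+O(\vep).
\]
By Lemma \ref{l:degree}, the integral tends to $K_f\cdot R$ as $\vep\to0$. We have proved

\begin{theorem}\label{t:area}
If the section $R$ is fixed pointwise by an automorphism of order $m\geq2$ over $B$, then
\[
K_f\cdot R=\int_{B^\circ}\omega\leq\frac{2b-2+s}{m}.
\]
\end{theorem}

\section{An Arakelov inequality for double covers}\label{s:arakelov}

Let $f:X\to B$ be as in Section \ref{s:length}. Let $\iota$ be an involution of $X$ over $B$ such that $X/\langle\iota\rangle$ is birational over $B$ to $C\times B$, where $C$ has genus $q$. On each smooth fiber, $\iota$ has
\[
n=2g+2-4q
\]
fixed points, and these form an unramified cover of $B^\circ$.

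Pass to a finite cover of $B$, unramified over $B^\circ$, on which this cover splits, and replace $X$ by the minimal resolution of its pull-back. The fibration remains semistable, the involution lifts, and both $\chi_f$ and $2b-2+s$ are multiplied by the degree. So in comparing these two numbers we may assume that the fixed points lie on sections $R_1,\dots,R_n$.

We saw that no component of a fiber is fixed pointwise. Hence the fixed locus of $\iota$ consists of $R_1,\dots,R_n$ and of some number $k\geq0$ of isolated points. The holomorphic Lefschetz formula for $\iota$ reads
\[
2\chi\bigl(\OO_{X/\langle\iota\rangle}\bigr)-\chi(\OO_X)=\frac k4-\frac14\sum_{j=1}^nK_X\cdot R_j .
\]
The quotient has only ordinary double points, so $\chi(\OO_{X/\langle\iota\rangle})=(q-1)(b-1)$. Substituting $K_X\cdot R_j=K_f\cdot R_j+2b-2$ and $g-1=2(q-1)+n/2$, we get
\[
\chi_f=\frac14\sum_{j=1}^nK_f\cdot R_j-\frac k4 .
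\]
Each of the $n$ terms is bounded by Theorem \ref{t:area} with $m=2$. This gives

\begin{theorem}\label{t:arakelov}
With the assumptions above,
\[
\chi_f\leq\frac n8\,(2b-2+s)=\frac{g+1-2q}{4}\,(2b-2+s).
\]
\end{theorem}

\begin{remark}
By Tsen's theorem, every hyperelliptic fibration satisfies the assumptions with $q=0$. The ratio $2\chi_f/(2b-2+s)$ is then at most $(g+1)/2$. Equality holds for the Teichm\"uller curves in the hyperelliptic component of the stratum $\mathcal H(g-1,g-1)$, where this ratio is the sum of the Lyapunov exponents \cite{EKZ}. It matters that all fibers are semistable and that $\Sigma$ also contains the points under the singular fibers of compact type; compare the discussion of this ratio in \cite{Bi}.
\end{remark}

\section{Conical singularities along the singular fibers}\label{s:cone}

In this section and the next, $f:X\to\PP^1$ is a non-isotrivial semistable fibration with at most five singular fibers. We choose $\Sigma$ with exactly five points, and put
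\[
d=g-1,\qquad A=K_X+F=K_f-F .
\]
Since $A\cdot F=2d$, we have
\begin{equation}\label{e:numbers}
K_X\cdot A=A^2-2d,\qquad K_X^2=A^2-4d,\qquad K_f^2=A^2+4d .
\end{equation}
Let $\delta$ be the total number of nodes of the fibers. Noether's formula $12\chi_f=K_f^2+\delta$ becomes
\begin{equation}\label{e:delta}
\delta=8d+12\chi(\OO_X)-A^2 .
\end{equation}

\subsection{The adjoint divisor}
The following two lemmas are standard facts of adjunction theory; compare \cite{TTZ}.

\begin{lemma}\label{l:nef}
The class $A$ is effective and nef.
\end{lemma}

\begin{proof}
Since $f$ is not isotrivial, $\chi_f>0$ \cite{BHPV}. The Riemann--Roch theorem for $f_*\OO_X(K_f)\otimes\OO_{\PP^1}(-1)$ gives $h^0(A)\geq\chi_f$, so $A$ is effective. If an irreducible curve $E$ had $A\cdot E<0$, then $E^2<0$ and hence $K_X\cdot E\geq-1$. This forces $K_X\cdot E=-1$ and $F\cdot E=0$, so that $E$ is a $(-1)$-curve in a fiber, which is excluded.
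\end{proof}

Contract $(-1)$-curves on which $A$ has degree zero, one after another, until none is left. We obtain a smooth surface $Y$, a morphism $\pi:X\to Y$ and a nef class $A_Y$ with $A=\pi^*A_Y$. Every $(-1)$-curve on $Y$ has positive degree with respect to $A_Y$, and $K_Y\cdot A_Y=K_X\cdot A$.

\begin{lemma}\label{l:ray}
Suppose that $(K_X+jA)\cdot A<0$ for some integer $j\geq1$. Then either $Y\simeq\PP^2$ and $j\deg A_Y<3$, or there is a morphism $p:X\to C$ onto a curve whose general fiber $L$ is a smooth rational curve with $jA\cdot L<2$.
\end{lemma}

\begin{proof}
The class $K_Y+jA_Y$ is not nef, whereas $A_Y$ is nef. By the cone theorem, $K_Y+jA_Y$ is negative on an extremal rational curve of $Y$. Such a curve is a $(-1)$-curve, a line in $Y\simeq\PP^2$, or a fiber of a $\PP^1$-bundle $Y\to C$. The first case is excluded by the construction of $Y$.
\end{proof}

\subsection{The orbifold inequality}
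We recall Langer's form of the Miyaoka--Yau inequality, in the case of normal crossings \cite[Theorem 0.1]{La}. Let $D=\sum(1-\vep_E)E$ be a divisor on $X$ with rational $\vep_E\in[0,1]$, whose support has only nodes, and suppose that a multiple of $K_X+D$ is effective. Then
\begin{equation}\label{e:langer}
(K_X+D)^2\leq3\Bigl(e\bigl(X\setminus\textstyle\bigcup E\bigr)+\displaystyle\sum_E\vep_E\,e(E^\circ)+\sum_x\vep_x'\vep_x''\Bigr).
\end{equation}
Here $x$ runs over the nodes of $\bigcup E$, the numbers $\vep_x'$, $\vep_x''$ belong to the two branches at $x$, and $E^\circ$ is $E$ with these nodes removed. Geometrically, $2\pi\vep_E$ is a cone angle along $E$.

From now on $E$ runs over the irreducible components of the five fibers above $\Sigma$. Let $g_E$ be the geometric genus of $E$, and let $\nu_E$ be the number of branches of nodes which lie on $E$. Put
\begin{equation}\label{e:kE}
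k_E=A\cdot E=K_X\cdot E=2g_E-2+\nu_E\geq0 .
\end{equation}
Then $e(E^\circ)=-k_E$ and $\sum_Ek_E=10d$.

\begin{lemma}\label{l:cone}
For all real numbers $\vep_E\in[0,1/3]$,
\begin{equation}\label{e:Q}
2d-A^2-\sum_E\vep_Ek_E+\sum_x\bigl(\vep_x'^{\,2}+\vep_x'\vep_x''+\vep_x''^{\,2}\bigr)\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may take the $\vep_E$ rational. We have
\[
K_X+D\sim_{\mathbb Q}K_f+3F-\sum\vep_EE\sim_{\mathbb Q}A+\tfrac73F+\sum\bigl(\tfrac13-\vep_E\bigr)E,
\]
so a multiple of $K_X+D$ is effective. Since $(\sum\vep_EE)^2=-\sum_x(\vep_x'-\vep_x'')^2$, it follows from \eqref{e:numbers} that
\[
(K_X+D)^2=A^2+16d-2\sum_E\vep_Ek_E-\sum_x(\vep_x'-\vep_x'')^2 .
\]
The complement of the five fibers has Euler characteristic $(-2d)(-3)=6d$. Substituting into \eqref{e:langer} gives \eqref{e:Q}.
\end{proof}

Three choices of the angles will be used.

\begin{corollary}\label{c:three}
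The following hold.
\begin{enumerate}[(a)]
\item $A^2<2d$, and $X$ is birationally ruled.
\item $7A^2\leq6d+9\chi(\OO_X)$. If equality holds, then $k_E=3$ for every $E$.
\item $\displaystyle\sum_E\frac{k_E}{k_E+2}\geq3A^2-d$.
\end{enumerate}
\end{corollary}

\begin{proof}
If all $\vep_E$ are equal to $\vep$, then \eqref{e:Q} says that
\[
A^2\leq2d-10d\vep+3\delta\vep^2 .
\]
For small $\vep>0$ this gives $A^2<2d$. Thus $K_X\cdot A<0$, and since $A$ is nef, all plurigenera of $X$ vanish. This proves (a).

For $\vep=1/5$ we get $25A^2\leq3\delta$, which by \eqref{e:delta} is the inequality in (b). If equality holds, the left side of \eqref{e:Q} has a minimum at an interior point of the cube $0\leq\vep_E\leq1/3$. Its partial derivatives vanish there, which means that $k_E=\frac35\nu_E$ for every $E$. By \eqref{e:kE}, $(g_E,\nu_E)$ is $(0,5)$ or $(1,0)$. In the second case $E$ would be a whole fiber of genus one. Hence $k_E=3$.

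Finally, since $\nu_E\leq k_E+2$,
\[
\sum_x\bigl(\vep_x'^{\,2}+\vep_x'\vep_x''+\vep_x''^{\,2}\bigr)\leq\frac32\sum_E\nu_E\vep_E^2\leq\frac32\sum_E(k_E+2)\vep_E^2 .
\]
Taking $\vep_E=k_E/(3k_E+6)$, we obtain
\[
2d-A^2\geq\frac16\sum_E\frac{k_E^2}{k_E+2}=\frac16\Bigl(10d-2\sum_E\frac{k_E}{k_E+2}\Bigr),
\]
and this is (c).
\end{proof}

\section{Fibrations with five singular fibers}\label{s:five}

We keep the notation of Section \ref{s:cone}, and we distinguish cases according to the value of $A^2$.

\subsection{Double covers}
\begin{lemma}\label{l:zero}
If $A^2=0$, then $g\leq3$.
\end{lemma}

\begin{proof}
By \eqref{e:numbers}, Lemma \ref{l:ray} applies with $j=2$. The surface $Y$ is not $\PP^2$, because $A_Y^2=0$ and $K_Y\cdot A_Y\neq0$. So there is a ruling $p:X\to C$ with $A\cdot L=0$, that is, $F\cdot L=2$. The map $(p,f):X\to C\times\PP^1$ has degree two. Its covering involution is a birational map over $\PP^1$, and it is biregular because the fibers of $f$ contain no $(-1)$-curves.

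If $q$ is the genus of $C$, then $\chi(\OO_X)=1-q$ and $\chi_f=g-q$. Theorem \ref{t:arakelov}, with $2b-2+s=3$, gives
\[
g-q\leq\frac34(g+1-2q),
\]
or $g+2q\leq3$.
\end{proof}

Suppose from now on that $A^2>0$. By the Kawamata--Viehweg vanishing theorem and \eqref{e:numbers},
\begin{equation}\label{e:h0}
h^0(K_X+A)=\chi(\OO_X)+A^2-d .
\end{equation}
If $\chi(\OO_X)\leq0$, this gives $A^2\geq d$, which contradicts Corollary \ref{c:three}(b). Since $X$ is ruled, it is therefore rational, and $\chi(\OO_X)=1$. Now \eqref{e:h0} and Corollary \ref{c:three}(b) give
\[
d-1\leq A^2\leq\frac{6d+9}{7}.
\]
Consequently, if $d\geq9$, then either $A^2=d-1$ or $A^2=d=9$. We rule out these two cases in turn.

\subsection{Trigonal pencils}
\begin{lemma}\label{l:trigonal}
If $A^2=d-1>0$, then $d\leq8$.
\end{lemma}

\begin{proof}
We have $(K_X+A)\cdot A=-2$, so Lemma \ref{l:ray} applies with $j=1$. If $Y\simeq\PP^2$, then $d-1=A_Y^2\leq4$. Otherwise there is a ruling $p:X\to\PP^1$ with $A\cdot L\leq1$. By the Hodge index theorem $A\cdot L>0$. Hence $A\cdot L=1$ and $F\cdot L=3$.

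Let $v$ be the number of components $E$ which lie in fibers of $p$ and have $k_E>0$. Since $A$ is nef and $A\cdot L=1$, each of them has $k_E=1$, and no two lie in the same fiber of $p$. Such an $E$ is a smooth rational curve with $K_X\cdot E=1$, so $E^2=-3$. At least three blow-ups are needed to produce a $(-3)$-curve in a fiber of a $\PP^1$-bundle. On the other hand, $X$ is obtained from a $\PP^1$-bundle over $\PP^1$ by $8-K_X^2=3d+9$ blow-ups. Therefore
\[
v\leq d+3 .
\]

Each fiber of $f$ has at most three components which are not contracted by $p$. So there are at most fifteen such components $E$, and the sum of their $k_E$ is $10d-v$. By the concavity of $k\mapsto k/(k+2)$,
\[
\sum_E\frac{k_E}{k_E+2}\leq\frac v3+15-\frac{450}{10d+30-v}.
\]
The right side increases with $v$ on $[0,d+3]$, since $450/(9d+27)^2<1/3$ for $d\geq2$. Together with Corollary \ref{c:three}(c), this gives
\[
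2d-3\leq\frac d3+16-\frac{50}{d+3},
\]
or $5d^2-42d-21\leq0$. This inequality fails for $d\geq9$.
\end{proof}

\subsection{Plane sextics}
\begin{lemma}\label{l:sextic}
The case $A^2=d=9$ does not occur.
\end{lemma}

\begin{proof}
Here equality holds in Corollary \ref{c:three}(b). Hence each of the five fibers has six components, all with $k_E=3$.

By \eqref{e:h0}, there is an effective divisor $Z\sim K_Y+A_Y$, and $A_Y\cdot Z=2A^2-2d=0$. So $A_Y$ has degree zero on every component of $Z$. If $Z\neq0$, then $Z^2<0$ by the Hodge index theorem, and some component $G$ of $Z$ satisfies $K_Y\cdot G=Z\cdot G<0$ and $G^2<0$. This is a $(-1)$-curve with $A_Y\cdot G=0$, contrary to the construction of $Y$. Thus $A_Y\sim-K_Y$. The rational surface $Y$ has $K_Y^2=9$, so $Y\simeq\PP^2$, and $\pi$ maps the components $E$ onto thirty distinct lines. These fall into five families of six lines, one family for each fiber.

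The class $A$ is positive on every component of every fiber of $f$. Hence an irreducible curve $G$ contracted by $\pi$ has $K_X\cdot G=-F\cdot G<0$. It is therefore a $(-1)$-curve and a section of $f$. It follows that $\pi$ is the blow-up of $9-K_X^2=36$ distinct points, and that each of these points lies on exactly one line of each family. Two lines from different families meet in one of the $36$ points, because distinct fibers of $f$ are disjoint.

Thus, for any two families, the $36$ points are in bijection with the pairs of lines taken one from each. Use the first two families to arrange the points in six rows and six columns. The third and fourth families then define two orthogonal Latin squares of order six, as in the usual correspondence between nets and Latin squares \cite{Yu}. By Tarry's theorem \cite{Tarry}, no such pair exists.
\end{proof}

Lemmas \ref{l:zero}, \ref{l:trigonal} and \ref{l:sextic} cover all cases with $d\geq9$. We conclude:

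\begin{theorem}\label{t:bound}
A non-isotrivial semistable fibration over $\PP^1$ with at most five singular fibers has genus at most $9$.
\end{theorem}

\section{Examples}\label{s:examples}

A semistable fibration with a singular fiber is not isotrivial, so this condition needs no further attention below.

\subsection{Genus nine}
The rational function
\[
\phi(x)=\frac{x^4+2\sqrt{-3}\,x^2+1}{x^4-2\sqrt{-3}\,x^2+1}
\]
is the quotient map for the four-group $V$ generated by $x\mapsto-x$ and $x\mapsto1/x$. Its six critical points are simple, and its critical values are the cube roots of unity. Consider on $\PP^1\times\PP^1$ the pencil
\begin{equation}\label{e:nine}
\phi(y)=t\,\phi(x)
\end{equation}
of curves of bidegree $(4,4)$ and genus $9$. Its base points are the $32$ points where $(\phi(x),\phi(y))$ is $(0,0)$ or $(\infty,\infty)$. Since $\phi$ is unramified over $0$ and $\infty$, the members of the pencil are smooth and pairwise transverse at these points. Blowing them up, we obtain a smooth surface $X$ fibered over the $t$-line, whose fibers are the members of the pencil.

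For $t=0$ and $t=\infty$, the fiber consists of four lines of each ruling, and it has $16$ nodes. For any other $t$, a point of \eqref{e:nine} is singular exactly when $x$ and $y$ are both critical points of $\phi$. This happens if and only if $t^3=1$, and each such point is a node because the critical points are simple. The class $K_X+F$ is the pull-back of the class of bidegree $(2,2)$, so $K_X$ is positive on every component of a fiber. Hence the fibration is semistable, with singular fibers exactly over $0$, $\infty$ and the cube roots of unity.

The fibers with $t^3=1$ are the unions of the graphs of four M\"obius transformations, taken from the tetrahedral group which normalizes $V$. Thus there are sixteen components with $k_E=2$ and twelve with $k_E=4$, and Corollary \ref{c:three}(c) is an equality.

\subsection{Genera three, four and five}
Let $H\subset V$ be a subgroup of order $2$ or $4$, acting diagonally on $\PP^1\times\PP^1$ and hence on the surface $X$ above. It preserves each fiber. The fixed points of its non-trivial elements are nodes of the fiber $t=1$. In suitable coordinates near such a node, $uv=t-1$ and the stabilizer acts by $(u,v)\mapsto(-u,-v)$. The quotient has the local equation $u'v'=(t-1)^2$. Therefore the minimal resolution of $X/H$ is a semistable fibration with five singular fibers, of genus $5$ or $3$.

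For genus $4$, take the pencil $xy=t\,zw$ on the cubic surface $x^3+y^3+z^3+w^3=0$, and blow up its twelve base points, at which the members are smooth and transverse. The fibers over $0$ and $\infty$ consist of two smooth plane cubics which meet transversally at three points. For the other values of $t$, comparing the gradients of the two equations shows that a singular point satisfies $x^3=y^3=-z^3=-w^3$, so that $t^3=1$. For $t=1$, put $(x,y,z,w)=(ac,bd,ad,bc)$. The cubic becomes $(a^3+b^3)(c^3+d^3)$, so this fiber consists of six lines with nine nodes. The other two cube roots of unity are equivalent to $t=1$ by rescaling $x$. As before, $K_X$ is positive on all components of fibers, so the fibration is semistable.

\subsection{The remaining examples}
A fibration of genus $2$ with five singular fibers is given in \cite{Tan}. In genus $6$ there is the Wiman--Edge pencil on the quintic del Pezzo surface, which has exactly five singular members, all of them nodal \cite{DFL}.

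For completeness we recall Beauville's construction \cite{Be} with six singular fibers. An isogeny of degree $g+1$ between elliptic curves induces a map $\psi:\PP^1\to\PP^1$ of degree $g+1$ on their quotients by $\pm1$. Its critical points are simple, and we may arrange that its critical values lie in a set $\{\pm a,\pm a^{-1}\}$. Take the double cover of $\PP^1\times\PP^1$ branched along the two curves $t=\pm\psi(x)$. These curves meet only over $t=0$ and $t=\infty$, and they meet transversally. The minimal resolution of the double cover is a semistable fibration of genus $g$ over the $t$-line. It is singular over $0$ and $\infty$, and smooth outside $\{0,\infty,\pm a,\pm a^{-1}\}$.

Collecting these examples, we have

\begin{theorem}\label{t:examples}
There are non-isotrivial semistable fibrations over $\PP^1$ with five singular fibers in genus $2$, $3$, $4$, $5$, $6$ and $9$, and with at most six singular fibers in every genus $g\geq2$.
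\end{theorem}

\appendix
\section{The hyperbolic metric near a singular fiber}\label{a:boundary}

In this appendix, we justify the identification of the area with a degree which was used in Theorem \ref{t:area}. The notation is that of Section \ref{s:length}.

Let $t$ be a local coordinate on $B$ centered at a point of $\Sigma$. Let $\bar X\to B$ be the family of stable curves obtained by contracting the $(-2)$-curves in the fibers. Its relative dualizing sheaf pulls back to $\OO_X(K_f)$. Near a node of the central fiber, $\bar X$ has an equation $zw=t^k$, and the inverse of the dualizing sheaf is generated by $z\pa_z-w\pa_w$.

We quote two facts from Wolpert \cite{Wo}. Away from the nodes, the hyperbolic metrics of the fibers of $\bar X$ extend continuously to $t=0$, with a positive limit. In a small neighborhood of a node, they are uniformly comparable to
\begin{equation}\label{e:collar}
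\frac\pi\Lambda\,\csc\Bigl(\frac{\pi\log(1/|z|)}{\Lambda}\Bigr)\frac{|dz|}{|z|},\qquad \Lambda=\log|t|^{-k}.
\end{equation}

\begin{lemma}\label{l:degree}
The form $\omega$ is integrable on $B^\circ$, and $\int_{B^\circ}\omega=K_f\cdot R$.
\end{lemma}

\begin{proof}
Choose a holomorphic frame of $N$ near $t=0$, and let $h(t)$ be the logarithm of its norm for $t\neq0$. If the image of $R$ in $\bar X$ avoids the nodes of the central fiber, then $h$ is bounded. If it passes through a node, then \eqref{e:collar} shows that
\[
-\log\log\frac1{|t|}-c\leq h(t)\leq c
\]
for some constant $c$. In either case, $h$ is bounded above and $h(t)/\log|t|\to0$ as $t\to0$.

On the punctured disc we have $\frac i\pi\pa\bar\pa h=\omega\geq0$. Hence $h$ extends to a subharmonic function on the disc, and its Riesz measure has no atom at the origin. Therefore the curvature current of the resulting singular metric on $N^{-1}$ over $B$ is the form $\omega$, with no mass on $\Sigma$. Its total mass is $\deg N^{-1}=K_f\cdot R$.
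\end{proof}

\end{document}
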